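\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Z}{\mathcal Z}
\newcommand{\U}{\mathcal U}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\sG}{\mathrm{sG}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

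\begin{document}
\title{The sine-Gordon model with logarithmic correlations\\ up to its sharp threshold in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We study the massive and massless sine-Gordon models over a logarithmically correlated Gaussian field on $\R^d$. For $d\ge2$, Vihko constructed these models when $\beta<2\pi(d+1)$. We construct them for every real coupling $z$ and all
\[
\beta<\beta_*(d):=\min\{4\pi d,\ 2\pi(d+2)\}.
\]
The renormalized partition function converges to an entire function of $z$, the correlation functions converge and are meromorphic in $z$, and for $z>0$ the field is non-Gaussian and has an infinite volume limit. For $d\le2$ this is the whole subcritical range. For $d\ge3$ it is smaller than the subcritical range $\beta<4\pi d$, and we prove that it is optimal. If $\beta\ge2\pi(d+2)$, then infinitely many cumulants diverge, and however the coupling $z\geq 0$ is tuned with the cutoff, every limit of the field is either Gaussian or has zero gradient in the interaction region. The construction uses a Girsanov transformation with a complex drift, whose higher order terms are switched off wherever the field gradient is large.
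\end{abstract}

\section{Introduction}
The sine-Gordon model on a compact set $\Lambda\subset\R^d$ is formally the probability measure
\begin{equation}
\Z^{-1}\exp\Big(2z\int_\Lambda\cos(\sqrt\beta\vp(x))\,dx\Big)\nu(d\vp),
\end{equation}
where $\nu$ is the law of a logarithmically correlated Gaussian field, $\beta>0$ and $z\in\R$. For $d=2$ it is a Euclidean quantum field theory. In every dimension it describes a gas of charges $\pm1$ with a logarithmic interaction, at inverse temperature $\beta$ and activity $z$.

We use the reference field and the regularization of Vihko \cite{Vi}. For $m>0$ and $\eps\in(0,\frac12]$, let $\E_{m,\eps}$ be the expectation for the smooth centered Gaussian field with covariance
\begin{equation}
K_\eps^m(x,y):=\int_{\eps^2}^\infty e^{-m^2s-\frac{|x-y|^2}{4s}}\frac{ds}{4\pi s}.
\end{equation}
We write $K^m:=K^m_0$ and $K^0(x,y):=-\frac1{2\pi}\log|x-y|$. Put
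\[
\alpha:=\frac\beta{4\pi},\qquad \delta:=d-\alpha,\qquad
\V(\eta):=\eps^{-\alpha}\sum_{\sigma=\pm1}\int\eta(x,\sigma)e^{i\sigma\sqrt\beta\vp(x)}dx .
\]
The generalized partition function and the regularized sine-Gordon expectation are
\begin{equation}
\Z_0(\eta|m,\eps):=\E_{m,\eps}\big[e^{\V(\eta)}\big],\qquad
\E_{\sG(z,\Lambda|m,\eps)}[\,\cdot\,]:=\frac{\E_{m,\eps}[\,\cdot\;e^{\V(z\1_\Lambda)}]}{\Z_0(z\1_\Lambda|m,\eps)}.
\end{equation}
(The sign of $\eta$ is opposite to that in \cite{Vi}.)

The effective coupling at length $\ell$ is $z\ell^\delta$, so the model is subcritical when $\beta<4\pi d$. In dimensions one and two it can be renormalized in this whole range by subtracting finitely many cumulants, a new one at each collapse point $\beta_n=(1-1/n)4\pi d$, $n$ even. Following \cite{LRV}, Vihko asks whether this picture persists for $d\ge3$. He constructs the model for $\beta<2\pi(d+1)$, and observes that his estimate of the dipole term cannot be pushed past $2\pi(d+2)$ \cite[Section 2.1]{Vi}. We show that the model exists up to exactly that value.

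\subsection{Main results}
Recall that $\beta_*=\min\{4\pi d,2\pi(d+2)\}$, so that $\beta<\beta_*$ means $\delta>0$ and $2\delta>d-2$. In this range let $N\ge0$ be the largest even integer with $N\delta\le d$. The \emph{neutral part} of the $n$th cumulant of $\V(\eta)$ is the part in which the $n$ charges $\sigma$ sum to zero. As in \cite{Vi}, we define
\begin{equation}\label{eq:ZR}
\Z_R(\eta|m,\eps):=\Z_0(\eta|m,\eps)\exp\Big(-\sum_{n\le N}\frac1{n!}\big(\text{neutral part of the $n$th cumulant of }\V(\eta)\big)\Big).
\end{equation}
Note that $N\le4$ if $d=3$, and $N\le2$ if $d\ge4$. \emph{All limits below are joint limits $(m,\eps)\to(m_0,0)$ with $m_0\in[0,\infty)$.} In particular they give the iterated limit $\lim_{m\to0}\lim_{\eps\to0}$.

Call a closed set $S\subset\R^d$ \emph{thin} if
\begin{equation}\label{eq:thin}
|\{w:|w-x|\le\ell,\ \dist(w,S)\le r\}|\le Cr\ell^{d-1}\qquad(x\in\R^d,\ 0<r\le\ell\le1).
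\end{equation}
The empty set and finite unions of compact Lipschitz hypersurfaces are thin. Fix a thin set $S$, a closed ball $D$ centered at $0$, and a bounded measurable $\rho\colon\R^d\to\R$ with compact support in the interior of $D$. Let $\U$ be the Banach space of $C^1$ functions $u\colon(\R^d\setminus S)\times\{\pm1\}\to\C$ which vanish outside $D$ and have $\|u\|_\U:=\sup(|u|+|\nabla u|)<\infty$. A function is \emph{piecewise $C^1$} if it lies in such a space for some $S$ and $D$. We call $u$ \emph{Hermitian} if $u(\cdot,-1)=\overline{u(\cdot,1)}$.

\begin{maintheorem}[Renormalizability of the partition function]\label{thm:A}
Let $d\ge1$ and $0<\beta<\beta_*$. Then $u\mapsto\Z_R(\rho u|m,\eps)$ converges, uniformly on compact subsets of $\U$, to an entire function which is strictly positive at Hermitian $u$.

In particular, for every compact $\Lambda$, the functions $\Z_R(z\1_\Lambda|m,\eps)$ converge locally uniformly in $z\in\C$. The limit $\Z_R(z,\Lambda|m_0)$ is entire, positive on $\R$, and even if $m_0=0$.
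\end{maintheorem}

Let $\D_{m_0}$ be the space of real $g\in C_c^\infty(\R^d)$, with the condition $\int g=0$ if $m_0=0$. Write $\vp(g)=\int\vp g$. Gradient fields are obtained by taking $g$ to be a derivative. The truncated correlation functions are the joint cumulants
\[
\mathcal C^{n,k}(z|m,\eps):=\E^T_{\sG(z,\Lambda|m,\eps)}\big[\V(f_1);\dots;\V(f_n);\vp(g_1);\dots;\vp(g_k)\big].
\]

\begin{maintheorem}[Existence of the correlation functions]\label{thm:B}
Let $0<\beta<\beta_*$, let $\Lambda$ be compact and $g_1,\dots,g_k\in\D_{m_0}$. Suppose that each $f_j$ is $\1_\Lambda$ times a piecewise $C^1$ function, or that $\partial\Lambda$ is thin and each $f_j$ is piecewise $C^1$. Suppose also that $k\ge1$, or $n>N$, or the spatial supports of $f_1,\dots,f_n$ have no common point.

Then $\mathcal C^{n,k}(z|m,\eps)$ converges locally uniformly on $\{z\in\C:\Z_R(z,\Lambda|m_0)\ne0\}$, which contains $\R$. The limit is meromorphic on $\C$. Its $q$th derivative at $0$ is the limit of the free field cumulant with $q$ additional entries $\V(\1_\Lambda)$.
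\end{maintheorem}

Bounded test functions are allowed in \cite{Vi}. Some regularity is necessary once $\beta>2\pi(d+1)$; see Remark~\ref{rem:rough}.

\begin{maintheorem}[Existence of the field]\label{thm:C}
Let $0<\beta<\beta_*$, $z\in\R$, and let $\Lambda$ be compact.
\begin{enumerate}
\item For $g\in\D_{m_0}$, $\E_{\sG(z,\Lambda|m,\eps)}[e^{t\vp(g)}]$ converges locally uniformly in $t\in\C$. The limits are the Laplace transforms of a probability measure $\nu_{z,\Lambda}$ on $\D_{m_0}'$, that is, on distributions, modulo constants if $m_0=0$. If $m_0=0$, then $\nu_{z,\Lambda}=\nu_{-z,\Lambda}$.
\item If $z>0$ and $g\in\D_{m_0}\setminus\{0\}$ is supported in $\Lambda$, then $\vp(g)$ is not Gaussian under $\nu_{z,\Lambda}$.
\item If $z\ge0$, then as $\Lambda\uparrow\R^d$ the characteristic functionals of $\nu_{z,\Lambda}$ converge to that of a Euclidean invariant probability measure on $\D_{m_0}'$.
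\end{enumerate}
\end{maintheorem}

Now let $d\ge3$ and $\beta\ge\beta_*$. Define the massless dipole weight and its second moment by
\begin{equation}\label{eq:s}
J_\eps(y):=\eps^{-2\alpha}\exp\Big(-2\alpha\int_\eps^\infty\big(1-e^{-\frac{|y|^2}{4r^2}}\big)\frac{dr}r\Big)\asymp(|y|+\eps)^{-2\alpha},\qquad s_\eps:=\frac1d\int_{|y|<1}|y|^2J_\eps(y)\,dy .
\end{equation}
Thus $s_\eps\asymp\int_\eps^1r^{2\delta+2-d}\,dr/r\to\infty$. Let $K:=K^{m_0}$, and let $T:=\beta\1_\Lambda\nabla K\nabla^*\1_\Lambda$, a bounded nonnegative operator on $L^2(\Lambda;\R^d)$.

\begin{maintheorem}[Sharpness of the threshold]\label{thm:D}
Let $d\ge3$, $\beta\ge2\pi(d+2)$, and let $\Lambda$ be compact. Along a sequence $(m,\eps)\to(m_0,0)$, let $z_\eps\ge0$ satisfy $z_\eps^2s_\eps\to a\in[0,\infty]$.
\begin{enumerate}
\item If $a<\infty$ and $g\in\D_{m_0}$, then the law of $\vp(g)$ under $\E_{\sG(z_\eps,\Lambda|m,\eps)}$ converges to the centered Gaussian law with variance
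\[
(g,Kg)-\beta\big(\nabla Kg,\,a(1+aT)^{-1}\nabla Kg\big)_{L^2(\Lambda)}.
\]
\item If $a=\infty$, in particular if $z_\eps=z>0$ is fixed, then $\vp(\partial_jg)\to0$ in probability for every $j$ and every $g\in C_c^\infty(\R^d)$ supported in $\Lambda$.
\item If $|\Lambda|>0$ and $k>d/(d-2)$, then the coefficient of $z^{2k}$ in $\log\Z_0(z\1_\Lambda|m,\eps)$ is asymptotic to a nonzero multiple of $s_\eps^k$. Hence no counterterm that is a polynomial in $z$ of bounded degree makes the partition function converge, uniformly near $z=0$, to a function which is nonzero at $0$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
The limit in part 1 is formally the free field weighted by $\exp(-\frac{a\beta}2\int_\Lambda|\nabla\vp|^2)$. A divergent $a$ cannot be cancelled by adding $b\int_\Lambda|\nabla\vp|^2$ to the exponent. Indeed, the cosine is bounded at fixed cutoff, so the partition function is infinite as soon as $b$ exceeds a constant independent of the cutoff. We make no claim about other field dependent counterterms, or about $\beta\ge4\pi d$ when $d\le2$.
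\end{remark}

\subsection{Strategy of the proofs, main novelties and structure of the article}
The outer argument is that of \cite{BW,Vi}: we bound $\Z_R$ uniformly for complex couplings, prove that its Taylor coefficients converge, and reach the correlation functions by a Cameron--Martin shift. In those papers the uniform bound comes from summing the Mayer expansion. We use only finitely many of its terms.

In Section~\ref{sec:pot} we bound each term by a polynomial in the local field gradient. Charged terms are damped by Gaussian integration, and neutral terms gain two powers of the ratio of scales by charge conjugation symmetry. In Section~\ref{sec:Z} we use the truncated expansion as the drift in a Girsanov transformation. Section~\ref{sec:cor} contains the proofs of Theorems~\ref{thm:B} and~\ref{thm:C}, and Section~\ref{sec:sharp} that of Theorem~\ref{thm:D}. Gaussian estimates are postponed to the appendices.

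The main novelties are the following.
\begin{itemize}
\item The polynomial growth of the drift is the obstruction identified in \cite{Me}. We remove it by switching off the terms of order at least two in each cube where the gradient is large. A gradient of size $L$ on a unit region then produces an error $L^p$ against a Gaussian cost $L^2$, and $p<2$ exactly when $\beta<2\pi(d+2)$. The resulting drift is bounded, so it may be complex, and this gives analyticity.
\item For $d\ge3$, to our knowledge, nothing was known about the field when $\beta\ge2\pi(d+1)$. Theorems~\ref{thm:A}--\ref{thm:D} cover all remaining $\beta$.
\item For $d=2$ and $\beta\in[6\pi,8\pi)$, the finite volume measure was known. The convergence for all complex $z$, the correlation functions, and the massless and infinite volume limits at arbitrary positive coupling appear to be new.
\end{itemize}

\subsection{Earlier results}
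In two dimensions, the model was constructed for $\beta<4\pi$ by Fr\"ohlich \cite{Fr}. Ultraviolet stability up to $8\pi$ is due to Benfatto, Gallavotti, Nicol\`o, Renn and Steinmann \cite{BGN,NRS}, and the idea of treating local large field regions separately goes back to this line of work. Dimock and Hurd \cite{DH} and Pelai\v c \cite{Pe} developed renormalization group constructions for $\beta<8\pi$; the latter covers the massive model on a torus at all real couplings. Our Lemma~\ref{lem:charged} is a form of the complex translation used for charged terms in \cite{DH}.

The flow equation for the Mayer coefficients is due to Brydges and Kennedy \cite{BK}. Bauerschmidt and Webb \cite{BW} used it to construct the massless model and its correlation functions for $\beta<6\pi$. They took the infinite volume limit by the inequalities of Fr\"ohlich and Park \cite{FP}, as we do. Vihko \cite{Vi} extended the finite volume construction to all dimensions.

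Lacoin, Rhodes and Vargas \cite{LRV} treated $d=1$ by a martingale method. Bonnefont, Rajam\"aki and Vargas \cite{BRV} recently extended it to $d=2$, all $\beta<8\pi$, real $z$ and a wide class of covariances, leaving the correlation functions to later work. Approximate potentials are used as drifts in \cite{LRV,GM,Me}. Meyer \cite{Me} proved order by order bounds for $d=2$ and $\beta<8\pi$, of the same nature as our Proposition~\ref{prop:local}, and constructed the measure for $\beta<48\pi/7$. The infinite volume problem at all couplings is listed there as open. The cancellation by charge conjugation appears in \cite{CHS,Me,BRV}. Finally, Radu \cite{Ra} proved a log-Sobolev inequality for the massive model with $d=2$ and $\beta<8\pi$. Our proofs use no estimates from these papers.

\subsection{Notation}
We write $\jb x=(1+|x|^2)^{1/2}$, $\|\cdot\|_D$ for the supremum norm on $D$, and $v_\sigma=v(\cdot,\sigma)$. For a scalar field $\phi$ put
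\[
v^\phi(x,\sigma):=e^{i\sigma\phi(x)}v(x,\sigma),\qquad \check v(x,\sigma):=v(x,-\sigma).
\]
We fix $\chi\in C_c^\infty(D;[0,1])$ equal to $1$ near $\supp\rho$. Constants may depend on $d,\beta,\rho,D,S,\chi$, on an upper bound for $m$, and on the indices $n,M,A$. They never depend on $m$ or $\eps$, and depend on scales only where indicated.

\section{The renormalized potential}\label{sec:pot}
Let $\W$ be a white noise on $(0,\infty)\times\R^d$ with intensity $\frac{dr}r\,dw$, and put
\[
b_{r,w}(x):=(2\alpha\pi^{-d/2})^{1/2}e^{-\frac{m^2r^2}2-\frac{|x-w|^2}{2r^2}},\qquad
\zeta_{\ell,\ell'}:=\int_\ell^{\ell'}\!\!\int b_{r,w}\,r^{-d/2}\,\W(dr\,dw).
\]
The covariance of $\zeta_{\ell,\ell'}$ is $\Gamma_{\ell,\ell'}(y)=2\alpha\int_\ell^{\ell'}e^{-m^2r^2-|y|^2/4r^2}dr/r$. Thus $\zeta_{\eps,\infty}$ has the law of $\sqrt\beta\vp$ under $\E_{m,\eps}$.

We multiply the coupling by a factor $\lambda$ and treat two regimes together:
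\begin{enumerate}
\item[(I)] $\beta<\beta_*$, $\lambda=1$ and $\gamma:=\delta$;
\item[(II)] $d\ge3$, $\beta\ge\beta_*$, $\lambda=s_\eps^{-1/2}$ and $\gamma:=(d-2)/2$.
\end{enumerate}
In both, $\gamma>0$, $\gamma\ge\delta$, $2\gamma\ge d-2$, and for $\eps\le\ell\le1$,
\begin{equation}\label{eq:regime}
\lambda\ell^\delta\le C\ell^\gamma,\qquad \lambda^2\int_\eps^\ell r^{2\delta+2-d}\frac{dr}r\le C\ell^{2\gamma+2-d}.
\end{equation}
For $\eps\le\ell\le\infty$ define $Z_\ell$ and the Taylor coefficients $U_\ell^n$ of the renormalized potential by
\[
Z_\ell(v):=\E\exp\Big(\lambda\eps^{-\alpha}\sum_\sigma\int\rho\,v_\sigma e^{i\sigma\zeta_{\eps,\ell}}\Big),\qquad \log Z_\ell(zv)=\sum_{n\ge1}z^nU^n_\ell(v).
\]
By a \emph{polynomial of degree $n$} we mean a functional $P(v)=\sum_{\boldsymbol\sigma}\int\kappa(\mathbf x,\boldsymbol\sigma)\prod_{j=1}^n\rho(x_j)v(x_j,\sigma_j)\,d\mathbf x$ with a bounded kernel $\kappa$. Each $U_\ell^n$ is one. A polynomial sees $v$ only on $\supp\rho$, so we may always replace a field $\phi$ by $\chi\phi$ or by $\phi(0)+\chi(\phi-\phi(0))$.

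The part of $P$ with $\sum_j\sigma_j=q$ is its part of \emph{charge} $q$. It equals $\frac1{2\pi}\int_0^{2\pi}e^{-iq\theta}P(v^\theta)d\theta$, and we indicate it by a second superscript. In regime (I),
\[
\Z_R(\rho u|m,\eps)=Z_\infty(u)e^{-\N(u)},\qquad \N:=\sum_{n\le N}U^{n,0}_\infty .
\]
The first coefficient is
\begin{equation}\label{eq:U1}
U_\ell^1(v)=\lambda\nu_\ell\sum_\sigma\int\rho v_\sigma,\qquad\nu_\ell:=\eps^{-\alpha}e^{-\Gamma_{\eps,\ell}(0)/2}=\ell^{-\alpha}\exp\Big(\alpha\int_\eps^\ell(1-e^{-m^2r^2})\frac{dr}r\Big).
\end{equation}
Put $\partial_hP(v):=\frac d{d\theta}P(v^{\theta h})|_{\theta=0}$ and
\[
F^n_{r,w}:=\partial_{b_{r,w}}U_r^n,\qquad Q^n_{r,w}:=\frac12\sum_{i+j=n}F^i_{r,w}F^j_{r,w},\qquad H^n_{r,\ell,w}(v):=\E\,Q^n_{r,w}(v^{\zeta_{r,\ell}}).
\]
For $n\ge2$ and a Borel set $G\subset\R^d$, define the localized coefficient
\begin{equation}\label{eq:UG}
U^n_\ell(G;v):=\int_\eps^\ell\frac{dr}r\int_G\frac{dw}{r^d}\,H^n_{r,\ell,w}(v).
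\end{equation}
With $\mathcal L_\ell:=\frac12\int\ell^{-d}\partial_{b_{\ell,w}}^2dw$, it is the solution of
\begin{equation}\label{eq:flow}
\ell\partial_\ell U_\ell^n(G)=\mathcal L_\ell U^n_\ell(G)+\int_G\frac{dw}{\ell^d}\,Q^n_{\ell,w},\qquad U^n_\eps(G)=0 .
\end{equation}
The heat equation $\ell\partial_\ell Z_\ell=\mathcal L_\ell Z_\ell$ shows that $\ell\partial_\ell U^1_\ell=\mathcal L_\ell U^1_\ell$ and that $U^n_\ell$ solves \eqref{eq:flow} with $G=\R^d$. Hence $U_\ell^n=U_\ell^n(\R^d)$; this is the recursion of \cite{BK}. Since the Gaussian fields are symmetric, $U^n_\ell$ is invariant under $v\mapsto\check v$. Therefore $F^n$ changes sign, while $Q^n$ and $H^n$ are invariant.

For $M\ge0$ we use the weighted norms
\[
\|v\|_{x,\ell,M}:=\sup_{y\notin S,\,\sigma}\frac{|v_\sigma(y)|+\ell|\nabla v_\sigma(y)|}{\jb{(y-x)/\ell}^M},\qquad
[\phi]_{x,\ell,M}:=\sup_y\frac{\ell|\nabla\phi(y)|}{\jb{(y-x)/\ell}^M}.
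\]
Here $v$ is $C^1$ off $S$, and $\phi$ is $C^1$ everywhere. Both decrease in $M$ and increase in $\ell$. The following bounds are immediate:
\begin{align}
&\|vv'\|_{x,\ell,M+M'}\le\|v\|_{x,\ell,M}\|v'\|_{x,\ell,M'},\qquad
\|v^\phi\|_{x,\ell,M+M'}\le e^{\sup|\mathrm{Im}\,\phi|}(1+[\phi]_{x,\ell,M})\|v\|_{x,\ell,M'},\label{eq:N1}\\
&\|v\|_{x',\ell,M}\le C\jb{(x-x')/\ell}^M\|v\|_{x,\ell,M},\qquad \|b_{\ell,w}\|_{x,\ell,M}\le C\jb{(x-w)/\ell}^{-M},\label{eq:N2}\\
&\|v\|_{x,\ell,M+M'}\le\jb{\dist(x,\supp v)/\ell}^{-M'}\|v\|_{x,\ell,M}.\label{eq:N3}
\end{align}
For a polynomial of degree $n$, we write $P=O_{x,\ell}(X)$ if $|P(v)|\le C_MX\|v\|^n_{x,\ell,M}$ for \emph{every} $M$. The same bound then holds for its parts of fixed charge and, by polarization, for its symmetric multilinear form. Since $M$ is arbitrary, the losses of weight in \eqref{eq:N1} are harmless.

We can now state the main results of this section.

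\begin{proposition}\label{prop:local}
Let $\eps\le\ell\le1$, and let $B$ be a cube of side at most $2\ell$ containing $x$. In both regimes $F^n_{\ell,x}=O_{x,\ell}(\ell^{n\gamma})$ for $n\ge1$. For $n\ge2$, all $M$, bounded $h\in C^1$, and $\phi\in C^1$ with $|\mathrm{Im}\,\phi|\le A$,
\begin{align}
|\partial_hU^n_\ell(B;v)|&\le C\ell^{n\gamma}\|h\|_{x,\ell,M}\|v\|^n_{x,\ell,M},\label{eq:der}\\
|U_\ell^n(B;v^\phi)-U_\ell^n(B;v)|&\le C\ell^{n\gamma}(1+[\phi]_{x,\ell,M})^n\|v\|^n_{x,\ell,M}.\label{eq:osc}
\end{align}
Moreover $U^{n,q}_\ell(B)=O_{x,\ell}(\ell^{n\gamma})$ if $q\ne0$ or $n\gamma>d$.
\end{proposition}

Summing \eqref{eq:osc} over cubes by means of \eqref{eq:N3}, and using \eqref{eq:U1} for $n=1$, we get
\begin{equation}\label{eq:global}
|U_\ell^n(u^\phi)-U_\ell^n(u)|\le C_\ell\|u\|_\U^n(1+\|\nabla\phi\|_D)^n\qquad(u\in\U,\ \phi\in C^1(D),\ |\mathrm{Im}\,\phi|\le A).
\end{equation}
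We will repeatedly use the following consequence of the Cauchy estimates. Holomorphic functions on a Banach space which are uniformly bounded on bounded sets are equicontinuous there. If they converge pointwise, they therefore converge uniformly on compact sets, together with their directional derivatives.

\begin{corollary}\label{cor:conv}
In regime (I), fix $\ell\in(0,1]$ and $n\ge1$. The quantities
\[
\mathrm{(i)}\ U^{n,q}_\ell(u)\ \text{ with $q\ne0$ or $n>N$},\qquad
\mathrm{(ii)}\ U_\ell^n(u^\phi)-U^n_\ell(u),\qquad
\mathrm{(iii)}\ U^n_\infty(u)-U^{n,0}_\ell(u),
\]
and their parts of fixed charge, are uniformly bounded for $\eps\le\ell$ and $(u,\phi)$ in bounded subsets of $\U\times C^1(D;\C)$. They converge as $(m,\eps)\to(m_0,0)$. If $m_0=0$, the limit of (iii) is unchanged by $u\mapsto u^\theta$ for constant $\theta$.
\end{corollary}

\subsection{Charged and neutral terms}
Throughout this subsection $0<r\le\ell\le1$.

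\begin{lemma}\label{lem:charged}
If $P=O_{w,r}(1)$, then $v\mapsto\E P(v^{\zeta_{r,\ell}})$ is $O_{w,r}(1)$. If $P$ has charge $q\ne0$, it is $O_{w,r}((r/\ell)^\alpha)$.
\end{lemma}
\begin{proof}
Write $\zeta=\zeta_{r,\ell}$ and $\Gamma=\Gamma_{r,\ell}$. The first claim follows from \eqref{eq:N1} and Lemma~\ref{lem:gauss}(1). For the second, let $s=\operatorname{sgn}q$ and $\tau(y,\sigma)=\exp(s\sigma[\Gamma(0)-\Gamma(y-w)])$. Then
\begin{equation}\label{eq:shift}
\E P(v^\zeta)=e^{-(|q|-\frac12)\Gamma(0)}\,\E\big[e^{-is\zeta(w)}P((\tau v)^\zeta)\big].
\end{equation}
Indeed, with $\mu=\sum_j\sigma_j\delta_{x_j}$, this reduces at the level of kernels to
\[
(\mu-s\delta_w,\Gamma(\mu-s\delta_w))=(\mu,\Gamma\mu)-2s\sum_j\sigma_j\Gamma(x_j-w)+\Gamma(0).
\]
We have $0\le\Gamma(0)-\Gamma(y)\le2\alpha\log\jb{y/r}+C$ and $|\nabla\Gamma|\le C/r$, so $\|\tau\|_{w,r,2\alpha}\le C$. The expectation on the right of \eqref{eq:shift} is thus bounded as in the first claim. The prefactor is at most $e^{-\Gamma(0)/2}\le C(r/\ell)^\alpha$.
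\end{proof}

Put $\omega_r(w):=\jb{\dist(w,S)/r}^{-2}$, with $\omega_r=0$ if $S=\emptyset$. A dyadic decomposition and \eqref{eq:thin} give
\begin{equation}\label{eq:omega}
\int_B\omega_r(w)\,dw\le Cr\ell^{d-1}\qquad\text{for cubes $B$ of side at most $2\ell$.}
\end{equation}

\begin{lemma}\label{lem:neutral}
Let $w\notin S$. Let $H=O_{w,r}(1)$ have degree $n\ge2$ and charge $0$, and satisfy $H(\check v)=H(v)$. If $|\mathrm{Im}\,\phi|\le A$, then for all $M$,
\[
|H(v^\phi)-H(v)|\le C\,\frac r\ell\Big(\frac r\ell+\omega_r(w)\Big)\,[\phi]_{w,\ell,M}\,(1+[\phi]_{w,\ell,M})^{n-1}\|v\|^n_{w,\ell,M}.
\]
\end{lemma}
\begin{proof}
Let $\tau(y,\sigma)=e^{i\sigma(\phi(y)-\phi(w))}$ and $c(y,\sigma)=v(w,\sigma)$. By neutrality $H(v^\phi)=H(\tau v)$. Write $\|\cdot\|=\|\cdot\|_{w,r,M+2}$. The mean value theorem gives
\begin{equation}\label{eq:mvt}
\|\tau-1\|\le C\frac r\ell[\phi]_{w,\ell,M},\qquad\|v-c\|\le C\Big(\frac r\ell+\omega_r(w)\Big)\|v\|_{w,\ell,M}.
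\end{equation}
In the second bound it is applied for $|y-w|<\dist(w,S)$. For other $y$, the two extra powers of the weight provide the factor $\omega_r(w)$.

Let $H'$ be the derivative of $H$ with respect to $v$. Using the multilinear bound on $H$ with weight $2M+4$, we obtain
\begin{align*}
H(\tau v)-H(v)&=H'(v)[(\tau-1)v]+O\big(\|v\|^n\|\tau-1\|^2(1+\|\tau-1\|)^{n-2}\big),\\
H'(v)[(\tau-1)v]&=H'(c)[(\tau-1)c]+O\big(\|v\|^{n-1}\|v-c\|\,\|\tau-1\|\big).
\end{align*}
Since $H$ is homogeneous of degree $n/2$ in each of $v_+$ and $v_-$, we have $H'(c)[(\tau-1)c]=(c_+c_-)^{n/2}H'(1)[\tau-1]$. By the symmetry of $H$ and the identity $\tau\check\tau=1$,
\[
H'(1)[\tau-1]=\tfrac12H'(1)[\tau+\check\tau-2]=-\tfrac12H'(1)[(\tau-1)(\check\tau-1)]=O(\|\tau-1\|^2).
\]
Inserting \eqref{eq:mvt} finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}
By \eqref{eq:U1}, $F^1_{\ell,x}=O_{x,\ell}(\lambda\ell^\delta)$, and $\lambda\ell^\delta\le C\ell^\gamma$. Let $n\ge2$ and assume the bound on $F^i$ for $i<n$. Then $Q^n_{r,w}=O_{w,r}(g_n(r))$, where $g_2(r):=\lambda^2r^{2\delta}$ and $g_n(r):=r^{n\gamma}$ for $n\ge3$. Lemma~\ref{lem:charged} gives
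\begin{equation}\label{eq:H}
H^{n,0}_{r,\ell,w}=O_{w,r}(g_n(r)),\qquad H^{n,q}_{r,\ell,w}=O_{w,r}\big((r/\ell)^\alpha g_n(r)\big)\quad(q\ne0).
\end{equation}
Apply \eqref{eq:N1} to the charged parts and Lemma~\ref{lem:neutral} to the neutral part. For $w\in B\setminus S$ we get
\begin{equation}\label{eq:maj}
|H^n_{r,\ell,w}(v^\phi)-H^n_{r,\ell,w}(v)|\le Cg_n(r)\Big[\Big(\frac r\ell\Big)^\alpha+\frac r\ell\Big(\frac r\ell+\omega_r(w)\Big)\Big](1+[\phi]_{x,\ell,M})^n\|v\|^n_{x,\ell,M}.
\end{equation}
The same bound holds for $|\partial_hH^n_{r,\ell,w}(v)|$ with $\|h\|_{x,\ell,M}$ in place of $(1+[\phi]_{x,\ell,M})^n$. For the neutral part, this follows by taking $\phi=\theta h$ and $\theta\to0$ in Lemma~\ref{lem:neutral}.

We insert these bounds in \eqref{eq:UG} and use \eqref{eq:omega}. It remains to note that
\[
\int_\eps^\ell g_n(r)\Big[\Big(\frac\ell r\Big)^\delta+\Big(\frac\ell r\Big)^{d-2}\Big]\frac{dr}r\le C\ell^{n\gamma}.
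\]
The first term is controlled because $g_n(r)\le Cr^{n\gamma}$ and $n\gamma>\delta$. The second is controlled by \eqref{eq:regime} if $n=2$, and because $n\gamma>d-2$ if $n\ge3$. This proves \eqref{eq:der} and \eqref{eq:osc}. The bound on $U^{n,q}_\ell(B)$ follows directly from \eqref{eq:H}.

To close the induction, tile $\R^d$ by cubes $B$ of side $\ell$ with centers $x_B$. Use \eqref{eq:der} with weight $M'=nM+d+1$, and then \eqref{eq:N2}:
\[
|F^n_{\ell,x}(v)|\le C\ell^{n\gamma}\sum_B\|b_{\ell,x}\|_{x_B,\ell,M'}\|v\|^n_{x_B,\ell,M}\le C\ell^{n\gamma}\|v\|^n_{x,\ell,M}\sum_B\jb{(x-x_B)/\ell}^{-d-1}.\qquad\qed
\]

\subsection{Proof of Corollary~\ref{cor:conv}}
The bounds on (i) and (ii) follow from Proposition~\ref{prop:local} and \eqref{eq:N3}. Here we use that an even $n>N$ satisfies $n\delta>d$, while for odd $n$ there is no neutral part.

We prove the convergence of (i) and (ii), for all $\ell$, by induction on $n$. The case $n=1$ is \eqref{eq:U1}. Convergence of (ii) at the orders $i<n$ implies convergence of $F^i_{r,w}(u)$, and hence of $Q^n_{r,w}(u)$. By equicontinuity and Lemma~\ref{lem:gauss}, $H^n_{r,\ell,w}(u)$ converges as well. Now apply dominated convergence in \eqref{eq:UG}. The majorants are \eqref{eq:H} and \eqref{eq:maj}, which decay in $\dist(w,D)$ by \eqref{eq:N3}.

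For (iii), let $\zeta=\zeta_{\ell,\infty}$ and $X^n(\phi):=U^n_\ell(u^\phi)-U^{n,0}_\ell(u)$. Since $Z_\infty(u)=\E Z_\ell(u^\zeta)$, we have, as formal power series,
\begin{equation}\label{eq:formal}
\sum_nz^n\big(U^n_\infty(u)-U^{n,0}_\ell(u)\big)=\log\E\exp\sum_nz^nX^n(\zeta).
\end{equation}
Thus (iii) is a polynomial in finitely many joint moments of the $X^i(\zeta)$. The functions $X^i$ depend only on $(\phi(0)\bmod2\pi,\ \phi-\phi(0))$. They converge uniformly on compact sets by (i) and (ii), and they grow polynomially in $\|\nabla\phi\|_D$ by \eqref{eq:global}. Lemma~\ref{lem:gauss}(2),(3) gives boundedness and convergence of the moments, and also the invariance when $m_0=0$. Parts of fixed charge are obtained by averaging over constant phases.\qed

\section{Analysis of the renormalized partition function}\label{sec:Z}
Fix an integer $n_*\ge2$ with $(n_*+1)\gamma>2d$; in regime (I) this gives $n_*\ge N$. Put
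\begin{equation}\label{eq:p}
p:=\max\Big\{\frac32,\ \frac{d-\gamma}{1+\gamma/2}\Big\}.
\end{equation}
Then $p<2$ in regime (I), and $p=2$ in regime (II). Theorem~\ref{thm:A} will follow from the next estimate.

\begin{theorem}\label{thm:stab}
In both regimes, for every $A>0$ there are $\ell_*\in(0,1)$ and $C<\infty$ with the following property. If $\eps<\ell_*$, $\|u\|_\U\le A$ and $\psi\in C^1(D;\R)$, then
\[
\widehat Z(u,\psi):=Z_{\ell_*}(u^\psi)\exp\Big(-\sum_{n=2}^{n_*}U^n_{\ell_*}(u)\Big)
\quad\text{satisfies}\quad|\widehat Z(u,\psi)|\le e^{C(1+\|\nabla\psi\|_D)^p}.
\]
If $u$ is Hermitian, then also $\widehat Z(u,\psi)\ge e^{-C(1+\|\nabla\psi\|_D)^p}$.
\end{theorem}

Replacing $\psi$ by $\psi(0)+\chi(\psi-\psi(0))$, we assume that $\psi\in C^1(\R^d)$ and that $\nabla\psi$ vanishes outside $D$. Let $\ell_k=2^{-k}$ and $\ell_*=\ell_{k_*}$, with $k_*$ to be chosen. We let the scale $\ell$ decrease from $\ell_*$, and regard $\log(\ell_*/\ell)$ as time. Then $\W$ defines a cylindrical Brownian motion, and $W_\ell:=\chi\zeta_{\ell,\ell_*}$ is a continuous martingale with values in $C^1$.

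Let $\mathcal B_k$ be the dyadic cubes of side $\ell_k$. For $k\ge k_*$ and $\ell\in[\ell_{k+1},\ell_k]$, say that $B\in\mathcal B_k$ is \emph{on} at scale $\ell$ if
\[
[\psi+W_r]_{x_B,\ell_k,d}<\ell_k^{-\gamma/2}\qquad\text{for all }r\in[\ell,\ell_k].
\]
Call $B$ \emph{bad} if it is not on at scale $\ell_{k+1}$. The number $\mathfrak n_k$ of bad cubes in $\mathcal B_k$ is finite, because $\nabla(\psi+W)$ is supported in $D$. The following lemma is proved in Appendix~\ref{app:large}.

\begin{lemma}\label{lem:large}
Let $\Xi:=\sum_{k\ge k_*}\ell_k^\gamma\mathfrak n_k$. For every $C_0>0$ there is $C$ such that, for all large enough $k_*$ (depending on $C_0$ but not on $\psi$), we have $\E e^{C_0\Xi}\le e^{C(1+\|\nabla\psi\|_\infty)^p}$.
\end{lemma}

\subsection{Uniform bounds: proof of Theorem~\ref{thm:stab}}
Until the last paragraph, constants are independent of $\ell_*$ and $\psi$.

\emph{Step 1: the approximate potential.} For $\ell\in(\ell_{k+1},\ell_k]$, let $G_\ell$ be the union of the cubes of $\mathcal B_k$ that are on at scale $\ell$. This set is adapted and right-continuous in time, and it changes finitely many times for $\ell\in[\eps,\ell_*]$. Define the deterministic quantities
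\[
\bar Q^n_{r,w}:=\E\,Q^n_{r,w}(u^{\zeta_{r,\ell_*}}),\qquad
c^n_\ell(G):=\int_\eps^\ell\frac{dr}r\int_G\frac{dw}{r^d}\,\bar Q^n_{r,w}=\E\,U^n_\ell(G;u^{\zeta_{\ell,\ell_*}}).
\]
By \eqref{eq:H}, $|\bar Q^n_{r,w}|\le Cr^{n\gamma}$. Also $c^n_{\ell_*}(\R^d)=U^n_{\ell_*}(u)$. Put
\[
V_\ell(\phi):=U^1_\ell(u^\phi)+\sum_{n=2}^{n_*}\big[U^n_\ell(G_\ell;u^\phi)-c^n_\ell(G_\ell)\big].
\]
Note that $V_\eps(\phi)=U^1_\eps(u^\phi)$ is the bare interaction, whatever $G_\eps$ is.

\emph{Step 2: the drift.} We solve
\begin{equation}\label{eq:ode}
I_\ell=\int_\ell^{\ell_*}\frac{dr}r\int\frac{dw}{r^d}\,\xi_{r,w}\,b_{r,w},\qquad
\xi_{\ell,w}:=\frac d{d\theta}V_\ell(\Phi_\ell+\theta b_{\ell,w})\Big|_{\theta=0},\qquad\Phi_\ell:=\psi+W_\ell+I_\ell .
\end{equation}
For each sample of $\W$, this is an ordinary differential equation for $I$ in $C_b^1(\R^d;\C)$. At fixed $\eps$ its right-hand side is locally Lipschitz in $I$. Picard iteration gives a unique adapted solution as long as
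\begin{equation}\label{eq:apriori}
\|I_\ell\|_\infty+\ell\|\nabla I_\ell\|_\infty\le1 .
\end{equation}

Assume \eqref{eq:apriori}, and put $\varpi(x):=\jb{\dist(x,D)/\ell}^{-d-1}$, so that $\int\varpi\le C$. Suppose $x$ belongs to $G_\ell$, or to its value immediately before the scale $\ell$ is reached. By continuity of $W$, we then have $1+[\Phi_\ell]_{x,\ell,d}\le C\ell^{-\gamma/2}$. By \eqref{eq:N1} and \eqref{eq:N3}, $\|u^{\Phi_\ell}\|_{x,\ell,M}\le C\ell^{-\gamma/2}\varpi(x)$ for $M\ge2d+1$. Proposition~\ref{prop:local} gives, for $2\le n\le n_*$ and cubes $B\ni x$ of side at most $2\ell$,
\begin{equation}\label{eq:on}
|F^n_{\ell,x}(u^{\Phi_\ell})|\le C\ell^{n\gamma/2}\varpi(x),\qquad|U^n_\ell(B;u^{\Phi_\ell})-c^n_\ell(B)|\le C\ell^\gamma\varpi(x).
\end{equation}
For the second bound we applied \eqref{eq:osc} both to $\Phi_\ell$ and to $\zeta_{\ell,\ell_*}$, and used Lemma~\ref{lem:gauss}(1). Directly from \eqref{eq:U1}, $|F^1_{\ell,w}(u^{\Phi_\ell})|\le C\ell^\gamma\varpi(w)$ for \emph{all} $w$.

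Next let $\ell\in(\ell_{k+1},\ell_k]$ and $B\in\mathcal B_k$, and suppose that $B\subset G_\ell$ or $w\in G_\ell$. Apply \eqref{eq:der} with a large weight. By \eqref{eq:N2}, moving the base point of the norm between $x_B$ and $w$ costs a fixed power of $\jb{(w-x_B)/\ell}$, which the decay of $b_{\ell,w}$ absorbs. Thus
\begin{equation}\label{eq:cross}
|\partial_{b_{\ell,w}}U^n_\ell(B;u^{\Phi_\ell})|\le C\ell^\gamma\varpi(w)\jb{(w-x_B)/\ell}^{-d-1}\qquad(2\le n\le n_*).
\end{equation}
Summing over $B\subset G_\ell$ gives
\begin{equation}\label{eq:xi}
|\xi_{\ell,w}|\le C\ell^\gamma\varpi(w)\qquad\text{for all }w .
\end{equation}
By \eqref{eq:ode}, the left side of \eqref{eq:apriori} is then at most $C\ell_*^\gamma$. We choose $\ell_*$ so that this is at most $\frac12$. The solution then exists down to $\ell=\eps$, and \eqref{eq:apriori}--\eqref{eq:xi} hold throughout.

\emph{Step 3: a complex Girsanov transformation.} Let $\mathcal M:=\int_\eps^{\ell_*}\!\int\xi_{\ell,w}\,\ell^{-d/2}\W(d\ell\,dw)$ be the It\^o integral. We claim that
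\begin{equation}\label{eq:girs}
Z_{\ell_*}(u^\psi)=\E\exp\Big(V_\eps(\Phi_\eps)-\mathcal M-\frac12\int_\eps^{\ell_*}\frac{d\ell}\ell\int\frac{dw}{\ell^d}\,\xi_{\ell,w}^2\Big).
\end{equation}
On the right, replace $\xi$ by the adapted process $\mathrm{Re}\,\xi+\theta\,\mathrm{Im}\,\xi$, also in the integral defining $I$. This process is deterministically bounded by \eqref{eq:xi}. The function $V_\eps$ is entire, and is bounded on fields with bounded imaginary part. Hence the expectation is entire in $\theta$. For real $\theta$ it equals $Z_{\ell_*}(u^\psi)$ by Girsanov's theorem. Taking $\theta=i$ proves \eqref{eq:girs}.

Apply It\^o's formula to $V_\ell(\Phi_\ell)$ between the changes of $G_\ell$. This is legitimate because $G_\ell$ has countably many possible values, and for each of them $V_\ell$ is an integral of exponentials $e^{i\sum_j\sigma_j\phi(x_j)}$ against bounded kernels which are $C^1$ in $\ell$. The It\^o correction cancels the term $\mathcal L_\ell$ in \eqref{eq:flow}. If $\mathcal J$ is the sum of the jumps, we find
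\[
V_\eps(\Phi_\eps)=V_{\ell_*}(\psi)+\mathcal J+\mathcal M+\int_\eps^{\ell_*}\frac{d\ell}\ell\int\frac{dw}{\ell^d}\Big[\xi_{\ell,w}^2-\1_{G_\ell}(w)\sum_{n=2}^{n_*}\big(Q^n_{\ell,w}(u^{\Phi_\ell})-\bar Q^n_{\ell,w}\big)\Big].
\]
The stochastic integral cancels in \eqref{eq:girs}. Therefore $\widehat Z(u,\psi)=\E e^{\mathcal R}$, where
\begin{equation}\label{eq:R}
\mathcal R=V_{\ell_*}(\psi)+\mathcal J+\int_\eps^{\ell_*}\frac{d\ell}\ell\int\frac{dw}{\ell^d}\Big[\frac12\xi_{\ell,w}^2-\1_{G_\ell}\sum_{n=2}^{n_*}Q^n_{\ell,w}(u^{\Phi_\ell})-\1_{G_\ell^c}\sum_{n=2}^{n_*}\bar Q^n_{\ell,w}\Big].
\end{equation}

\emph{Step 4: the remainder.} By \eqref{eq:U1} and \eqref{eq:on}, $|V_{\ell_*}(\psi)|\le C\ell_*^{\gamma-d}$.

Inside a dyadic interval, a jump removes bad cubes from $G_\ell$, each at most once. At $\ell=\ell_{k+1}$, the set $G_\ell$ changes by cubes of $\mathcal B_{k+1}$ which are bad or have a bad parent. Every cube involved in a jump lies in $G_\ell$ just before or just after it. So \eqref{eq:on} applies, and $|\mathcal J|\le C\Xi$.

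Let $\ell\in(\ell_{k+1},\ell_k]$. On $G_\ell^c$, the bracket in \eqref{eq:R} is at most $C\ell^{2\gamma}$, and $|G_\ell^c|\le C\ell^d\mathfrak n_k$. For $w\in G_\ell$, write $F^n=F^n_{\ell,w}(u^{\Phi_\ell})$ and $F=\sum_{n\le n_*}F^n$. The bracket equals
\[
\frac12\sum_{\substack{i,j\le n_*\\ i+j>n_*}}F^iF^j+\frac12(\xi_{\ell,w}-F)(\xi_{\ell,w}+F).
\]
The first sum is at most $C\ell^{(n_*+1)\gamma/2}\varpi(w)$. Next, $|\xi_{\ell,w}+F|\le C\ell^\gamma$, while \eqref{eq:cross} gives
\[
|\xi_{\ell,w}-F|\le C\ell^\gamma\sum_{B\in\mathcal B_k\text{ bad}}\jb{(w-x_B)/\ell}^{-d-1}.
\]
Hence the $w$-integral in \eqref{eq:R} is at most $C\ell^{(n_*+1)\gamma/2-d}+C\ell^{2\gamma}\mathfrak n_k$. By the choice of $n_*$, we obtain the pathwise bound
\[
|\mathcal R|\le C(1+\ell_*^{\gamma-d})+C_0\Xi,
\]
with $C_0$ independent of $\ell_*$.

Now fix $k_*$ so large that Lemma~\ref{lem:large} also applies. This proves the upper bound. If $u$ is Hermitian, then $V_\ell$ is real on real fields, so $I$ and $\mathcal R$ are real. Jensen's inequality gives $\E e^{-C_0\Xi}\ge1/\E e^{C_0\Xi}$, and the lower bound follows.\qed

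\subsection{Convergence: proof of Theorem~\ref{thm:A}}
Let $\|u\|_\U\le A$, and take $\ell_*$ from Theorem~\ref{thm:stab}. For $\eps<\ell_*$,
\begin{equation}\label{eq:ZRhat}
\Z_R(\rho u|m,\eps)=\E\big[\widehat Z(u,\zeta_{\ell_*,\infty})\big]\exp\Big(\sum_{n=2}^{n_*}U^n_{\ell_*}(u)-\N(u)\Big).
\end{equation}
The last exponent is a finite sum of terms of type (i) in Corollary~\ref{cor:conv}, minus neutral parts of terms of type (iii). So it is bounded. Since $p<2$, Theorem~\ref{thm:stab} and Lemma~\ref{lem:gauss}(2) show that $|\Z_R|\le C$, and that $\Z_R\ge1/C$ for Hermitian $u$.

The $n$th Taylor coefficient of $z\mapsto\log\Z_R(z\rho u|m,\eps)$ is
\[
\big(U^n_\infty-U^{n,0}_1\big)(u)-\1_{n\le N}\big(U^{n,0}_\infty-U^{n,0}_1\big)(u)+\1_{n>N}U^{n,0}_1(u),
\]
which converges by Corollary~\ref{cor:conv}. Hence the Taylor coefficients of $z\mapsto\Z_R(z\rho u|m,\eps)$ converge. As $A$ is arbitrary, the uniform bound implies pointwise convergence on $\U$. The convergence is then uniform on compact sets, and the limit is entire.

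If $m_0=0$, the limiting coefficients are invariant under $u\mapsto u^\pi=-u$. The statement about $\Lambda$ is the case $\rho=\1_\Lambda$, $S=\emptyset$, $u=z\chi$.\qed

\section{Correlation functions and the existence of the field}\label{sec:cor}
We choose $\rho$ and $u_0$ with $\rho u_0=\1_\Lambda$. In the first case of Theorem~\ref{thm:B}, and for Theorem~\ref{thm:C}, take $\rho=\1_\Lambda$ and $u_0=\chi$. In the second case of Theorem~\ref{thm:B}, take $\rho$ to be the indicator of a large ball and $u_0=\1_\Lambda$. In either case $f_j=\rho v_j$ with $v_j\in\U$, for suitable $S$ and $D$.

Let $g$ be a complex linear combination of elements of $\D_{m_0}$, and let $h=\sqrt\beta K^m_\eps g$. Then $h\to\sqrt\beta Kg$ in $C^1(D)$ and $(g,K_\eps^mg)\to(g,Kg)$, where $K=K^{m_0}$ and $(\cdot,\cdot)$ is bilinear. Let $v\in\U$ and $u=zu_0+v$. The Cameron--Martin formula, continued analytically in $g$, gives
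\begin{equation}\label{eq:CM}
\E_{\sG(z,\Lambda|m,\eps)}\big[e^{\vp(g)+\V(\rho v)}\big]=e^{\frac12(g,K^m_\eps g)}\frac{Z_\infty(u^h)}{Z_\infty(zu_0)}
=e^{\frac12(g,K^m_\eps g)}\,\frac{\Z_R(\rho u^h)}{\Z_R(z\rho u_0)}\,e^{\N(u^h)-\N(u)}\,e^{\N(u)-\N(zu_0)}.
\end{equation}
The difference $\N(u^h)-\N(u)$ converges uniformly on compact sets of $(u,h)$. To see this, write $U^{n,0}_\infty=(U^{n,0}_\infty-U^{n,0}_1)+U^{n,0}_1$ and use (iii) and (ii) of Corollary~\ref{cor:conv}. Thus only the last factor in \eqref{eq:CM} can diverge.

\subsection{Proof of Theorem~\ref{thm:B}}
Take $v=\sum_j\mu_jv_j$ and $g=\sum_lt_lg_l$. The cumulant is obtained by differentiating the logarithm of \eqref{eq:CM} once in each $\mu_j$ and $t_l$ at zero. By Theorem~\ref{thm:A}, the ratio of partition functions contributes a convergent sequence of entire functions of $z$ divided by $\Z_R(z\1_\Lambda|m,\eps)^{n+k}$. The first and third factors contribute convergent polynomials in $z$. The last factor contributes nothing if $k\ge1$ or $n>N$, since its exponent is independent of $g$ and has degree at most $N$ in $v$.

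In the remaining case, multiplying by smooth cutoffs, we may assume that the supports of the $v_j$ have no common point. We must show that the multilinear forms $U^{i,0}_\infty(v_1,\dots,v_n,u_0,\dots,u_0)$, $i\le N$, converge. By Corollary~\ref{cor:conv}(iii), we may replace $U_\infty^{i,0}$ by $U_1^{i,0}$. By compactness, $\max_j\dist(w,\supp v_j)$ is bounded below uniformly in $w$. Hence \eqref{eq:H} and \eqref{eq:N3} bound the polarized integrand in \eqref{eq:UG} by $C_Mr^M\jb w^{-d-1}$ for every $M$, and dominated convergence applies.

Finally, at fixed cutoff each $z$-derivative inserts $\V(\1_\Lambda)$ into the cumulant. Derivatives converge because the convergence is locally uniform.\qed

\begin{remark}\label{rem:rough}
If $2\pi(d+1)<\beta<\beta_*$, Theorem~\ref{thm:B} fails for general bounded $f_j$, already for $z=m_0=0$, $n=2$ and $k=1$. Take $f_1=\theta(x)e^{ik\cdot x}\1_{\sigma=1}$ and $f_2=\theta(x)e^{-ik\cdot x}\1_{\sigma=-1}$, with $\theta\in C_c^\infty$ real and $k\in\R^d$. With $h=\sqrt\beta K^0g_1$, the limit is a nonzero multiple of
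\[
\iint\theta(x)\theta(y)\sin(k\cdot(x-y))\frac{h(x)-h(y)}{|x-y|^{2\alpha}}\,dx\,dy=|k|^{2\alpha-d-1}\Big(c\int\theta^2\,\frac k{|k|}\cdot\nabla h+o(1)\Big)
\]
as $|k|\to\infty$, where $c>0$. This is unbounded in $k$ for suitable $\theta$. Convergence for all bounded $f_1,f_2$ would thus contradict the uniform boundedness principle.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:C}}
We need the following inequality \cite{Gi,FP}, and recall its proof.

\begin{lemma}\label{lem:gin}
For real $g$ and $z\ge0$, $\E_{\sG(z,\Lambda|m,\eps)}[\cos\vp(g)]$ is nondecreasing in $z$ and in $\Lambda$.
\end{lemma}
\begin{proof}
It suffices to show that $\cos\vp(g)$ and $\cos\sqrt\beta\vp(x)$ have nonnegative covariance under any weight $\exp\int\varrho\cos\sqrt\beta\vp$ with $\varrho\ge0$ bounded and compactly supported. Write two independent copies of the free field as $\vp_1\pm\vp_2$, where $\vp_1,\vp_2$ are independent and identically distributed. The covariance is a positive multiple of
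\[
\E\Big[\prod_{j=1,2}\sin\vp_j(g)\sin\sqrt\beta\vp_j(x)\ \exp\Big(2\int\varrho\cos\sqrt\beta\vp_1\cos\sqrt\beta\vp_2\Big)\Big].
\]
Expanding the exponential gives a sum of integrals of squares.
\end{proof}

\emph{Part 1.} Take $v=0$ in \eqref{eq:CM} and replace $g$ by $tg$. The last factor is $1$, so we get locally uniform convergence in $t$. At $t=i$ the limit is positive definite and continuous in $g\in\D_{m_0}$, and Minlos' theorem provides $\nu_{z,\Lambda}$. If $m_0=0$, every factor of the limit is even in $z$.

\emph{Part 2.} For real $t$, let $L(t):=\log\int e^{t\vp(g)}d\nu_{z,\Lambda}-\frac{t^2}2(g,Kg)$. By \eqref{eq:CM},
\[
L(t)=\lim\log\frac{\E\widehat Z(z\chi,\zeta_{\ell_*,\infty}+th)}{\E\widehat Z(z\chi,\zeta_{\ell_*,\infty})}.
\]
Theorem~\ref{thm:stab} gives $|L(t)|\le C(1+|t|)^p$ with $p<2$. If $\vp(g)$ were Gaussian, it would be centered by symmetry, and $L$ would be a multiple of $t^2$. Hence $L=0$, and $\vp(g)$ would have the same law at the couplings $0$ and $z$. By Lemma~\ref{lem:gin}, its law, and so its variance, would be the same at all couplings in $[0,z]$.

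By Theorem~\ref{thm:B} the variance is analytic in the coupling, and its Taylor coefficients are the limits of $\partial_t^2U^n_\infty(\chi^{th})|_{t=0}$. Now let $h$ denote the limit $\sqrt\beta Kg$. If $m_0>0$, the first coefficient is $-c\int_\Lambda h^2$ with $c>0$, by \eqref{eq:U1}. If $m_0=0$, we use the explicit formula
\begin{equation}\label{eq:U2}
U^2_\ell(\chi^\phi)=\lambda^2\nu_\ell^2\iint_{\Lambda^2}\Big[(e^{\Gamma_{\eps,\ell}(x-y)}-1)\cos(\phi(x)-\phi(y))+(e^{-\Gamma_{\eps,\ell}(x-y)}-1)\cos(\phi(x)+\phi(y))\Big]dx\,dy .
\end{equation}
Here $\nu_\infty\to0$, and $\nu_\infty^2e^{\Gamma_{\eps,\infty}(x-y)}\to c|x-y|^{-2\alpha}$ with a majorant of the same form. As $2\alpha<d+2$, the second coefficient is $-c\iint_{\Lambda^2}|x-y|^{-2\alpha}(h(x)-h(y))^2$.

Since $\int_\Lambda gh=\sqrt\beta(g,Kg)>0$, the function $h$ is not a.e.\ zero on $\Lambda$. It is not a.e.\ constant there if $\int g=0$. So the variance is not constant in the coupling, a contradiction.

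\emph{Part 3.} By Lemma~\ref{lem:gin}, $\int e^{i\vp(g)}d\nu_{z,\Lambda}$ is nondecreasing in $\Lambda$ and lies in $[e^{-(g,Kg)/2},1]$. It therefore has the same limit along all sequences $\Lambda$ which eventually contain every ball. This limit is Euclidean invariant and positive definite, and it is continuous at $g=0$ by the lower bound. Minlos' theorem applies.\qed

\section{The model at and above the threshold}\label{sec:sharp}
We now work in regime (II), with $\rho=\1_\Lambda$ and $S=\emptyset$. Inner products and traces are in $L^2(\Lambda;\R^d)$. With the mass set equal to $m_0$, define
\[
\dot T_r:=\int\frac{dw}{r^d}\,\nabla b_{r,w}\otimes\nabla b_{r,w},\qquad T_\ell:=\int_0^\ell\dot T_r\frac{dr}r .
\]
These operators are nonnegative, with $\|T_r\|\le Cr^{d-2}$ and $\Tr\dot T_r\le Cr^{-2}$. Moreover $T_\infty=T$, and $T_\ell-T_r$ is the limiting covariance of $\nabla\zeta_{r,\ell}$. We first identify the limits of the Taylor coefficients.

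\begin{lemma}\label{lem:quad}
For $\ell\le1$, uniformly for $\phi$ in compact subsets of $C^1(D)$,
\[
U^n_\ell(\chi^\phi)-U_\ell^n(\chi)\longrightarrow\begin{cases}\frac{(-1)^k}2(\nabla\phi,T_\ell^{k-1}\nabla\phi),&n=2k,\\0,&n\text{ odd}.\end{cases}
\]
\end{lemma}
\begin{proof}
By \eqref{eq:global} and Vitali's theorem, it suffices to prove pointwise convergence for real $\phi$; the derivatives in $\phi$ then converge too. The case $n=1$ holds because $\lambda\to0$.

For $n=2$ use \eqref{eq:U2}. Since $\lambda\to0$, only the term containing $e^{\Gamma_{\eps,\ell}(x-y)}$ survives, and only near $x=y$. We have
\[
\Big|\log\frac{\nu_\ell^2e^{\Gamma_{\eps,\ell}(y)}}{J_\eps(y)}\Big|\le C\int_0^\ell r^2\min\Big(1,\frac{|y|^2}{r^2}\Big)\frac{dr}r+C\frac{|y|^2}{\ell^2},
\]
which tends to $0$ as $y\to0$. By \eqref{eq:s} and rotation invariance, $\lambda^2J_\eps(y)y_iy_j\1_{|y|<1}dy$ has total mass $\delta_{ij}$ and concentrates at $0$. Also, $\cos(\phi(x+y)-\phi(x))-1=-\frac12(y\cdot\nabla\phi(x))^2+o(|y|^2)$ uniformly, and $\1_\Lambda(\cdot+y)\to\1_\Lambda$ in $L^1$. The limit is therefore $-\frac12\int_\Lambda|\nabla\phi|^2$.

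Let $n\ge3$ and argue by induction. At lower orders, $F^{2j}_{r,w}(\chi^\phi)\to(-1)^j(\nabla b_{r,w},T_r^{j-1}\nabla\phi)$, and the odd terms tend to $0$. Thus $Q^n_{r,w}(\chi^\phi)$ tends to $0$ for odd $n$. For $n=2k$ it tends to a quadratic form $\mathcal Q_{r,w}(\phi)$, and
\begin{equation}\label{eq:Qlim}
\int\frac{dw}{r^d}\mathcal Q_{r,w}(\phi)=\frac{(-1)^k}2\sum_{i+j=k}(\nabla\phi,T_r^{i-1}\dot T_rT_r^{j-1}\nabla\phi)=\frac{(-1)^k}2\,r\partial_r(\nabla\phi,T_r^{k-1}\nabla\phi).
\end{equation}
By Lemma~\ref{lem:gauss}, $H^n_{r,\ell,w}(\chi^\phi)-H^n_{r,\ell,w}(\chi)$ tends to $\E[\mathcal Q_{r,w}(\phi+\zeta_{r,\ell})-\mathcal Q_{r,w}(\zeta_{r,\ell})]=\mathcal Q_{r,w}(\phi)$. For $n\ge3$, the majorant \eqref{eq:maj} is independent of $\eps$ and integrable down to $r=0$. Integrating \eqref{eq:Qlim} proves the claim.
\end{proof}

We also recall a Gaussian integral. If $X$ is a centered Gaussian vector with trace class covariance $T'$, and $E\ge0$ is bounded and invertible, then
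\begin{equation}\label{eq:gint}
\E e^{-\frac12(v+X,E(v+X))}=\det(1+ET')^{-1/2}e^{-\frac12(v,(E^{-1}+T')^{-1}v)}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:D}, part 1]
Let $a_\eps=z_\eps^2s_\eps$, so that $z_\eps=\lambda\sqrt{a_\eps}$. Take $\ell_*$ from Theorem~\ref{thm:stab} with $A=(\sqrt a+1)\|\chi\|_\U$. For real $\psi$, put
\[
R_\eps(\psi):=\frac{Z_{\ell_*}(\sqrt{a_\eps}\,\chi^\psi)}{Z_{\ell_*}(\sqrt{a_\eps}\,\chi)}.
\]
Expanding the numerator in powers of the coupling expresses it as an integral of $e^{i\sum_j\sigma_j\psi(x_j)}$ against a positive measure. Hence $0<R_\eps\le1$.

Let $\psi_\eps\to\psi$ in $C^1(D;\R)$. The functions $y\mapsto\widehat Z(y\chi,\psi_\eps)$ and $y\mapsto\widehat Z(y\chi,0)$ are holomorphic and uniformly bounded on the disc $|y|<\sqrt a+1$. They equal $1$ at $y=0$, and are bounded below on the real diameter. By Lemma~\ref{lem:quad}, the ratio of any subsequential limits of these two functions equals
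\[
\exp\big(-\tfrac12(\nabla\psi,y^2(1+y^2T_{\ell_*})^{-1}\nabla\psi)\big)
\]
near $y=0$. By analytic continuation it does so on the whole real diameter. Therefore
\[
R_\eps(\psi_\eps)\to\exp\big(-\tfrac12(\nabla\psi,E\nabla\psi)\big),\qquad E:=a(1+aT_{\ell_*})^{-1}.
\]

Let $h=\sqrt\beta K_\eps^mg$. The first equality in \eqref{eq:CM} gives, for real $t$,
\[
\E_{\sG(z_\eps,\Lambda|m,\eps)}[e^{t\vp(g)}]=e^{\frac{t^2}2(g,K_\eps^mg)}\,\frac{\E R_\eps(\zeta_{\ell_*,\infty}+th)}{\E R_\eps(\zeta_{\ell_*,\infty})}.
\]
We pass to the limit by Lemma~\ref{lem:gauss}(3) and bounded convergence. If $a=0$ the ratio tends to $1$. If $a>0$, apply \eqref{eq:gint} with $T'=T-T_{\ell_*}$, for which $(E^{-1}+T')^{-1}=a(1+aT)^{-1}$. In both cases the Laplace transforms converge to that of the stated Gaussian law.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}, part 2]
Let $v$ be a smooth vector field supported in $\Lambda$, and fix $a'\in(0,\infty)$. For the coupling $(a'/s_\eps)^{1/2}$, part 1 shows that $\vp(\nabla^*v)$ has a Gaussian limit with variance
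\[
\beta^{-1}\big(v,[T-aT'']v\big)=\beta^{-1}\big(v,T(1+a'T)^{-1}v\big)\le\frac{\|v\|_{L^2}^2}{\beta a'},\qquad aT'':=a'T(1+a'T)^{-1}T .
\]
Eventually $z_\eps\ge(a'/s_\eps)^{1/2}$, so Lemma~\ref{lem:gin} gives
\[
\liminf\E_{\sG(z_\eps,\Lambda|m,\eps)}[\cos\vp(\nabla^*v)]\ge\exp\big(-\|v\|^2_{L^2}/2\beta a'\big).
\]
Let $a'\to\infty$. Applying this to all multiples of $v$ shows that the characteristic function of $\vp(\nabla^*v)$ tends to $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}, part 3]
The coefficient in question is $s_\eps^kU^{2k}_\infty(\chi)$. Since $2k\gamma>d$, the bound \eqref{eq:H} allows dominated convergence in \eqref{eq:UG} itself. By \eqref{eq:Qlim},
\[
U_1^{2k}(\chi)\to\frac{(-1)^k}2\int_0^1\Tr\big[(r\partial_rT_r^{k-1})(T_1-T_r)\big]\frac{dr}r=\frac{(-1)^k}2\int_0^1\Tr\big[T_r^{k-1}\dot T_r\big]\frac{dr}r .
\]
The boundary term in the integration by parts is $O(r^{(k-1)(d-2)-2})$, which vanishes as $r\to0$. The last integrand is strictly positive. Indeed, $T_r$ and $\dot T_r$ are nonnegative, are nonzero as $|\Lambda|>0$, and have the same kernel, namely the fields whose extension by zero is divergence free.

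Let $T'=T-T_1$. Arguing as in \eqref{eq:formal}, and using Lemma~\ref{lem:quad} and \eqref{eq:gint}, we see that $U^{2k}_\infty(\chi)-U^{2k}_1(\chi)$ converges to the coefficient of $y^k$ in
\[
-\tfrac12\log\det\big(1+y(1+yT_1)^{-1}T'\big)=-\frac12\int_0^1\Tr\big[y(1+y(T_1+\theta T'))^{-1}T'\big]d\theta .
\]
This coefficient is $\frac{(-1)^k}2\int_0^1\Tr[(T_1+\theta T')^{k-1}T']\,d\theta$. It has the same sign as the first contribution, so $U^{2k}_\infty(\chi)$ has a nonzero limit.

The last assertion follows because uniform convergence near $0$, to a function nonzero at $0$, forces the Taylor coefficients of the logarithm of positive order to converge.
\end{proof}

\appendix
\section{Estimates for the free field}
We use Gaussian concentration in the following form \cite[Section 4.5]{Bo}. If a functional $X$ of the white noise changes by at most $L\|h\|_{L^2}$ under each Cameron--Martin shift $h$, then $\mathbb P(|X-\E X|>t)\le2e^{-t^2/2L^2}$.

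\begin{lemma}\label{lem:gauss}
The following hold uniformly for $m$ in a bounded interval.
\begin{enumerate}
\item Each moment of $[\zeta_{r,\ell}]_{w,r,1}$ is bounded uniformly in $w$ and $0<r\le\ell\le1$.
\item For fixed $\ell$, $\|\nabla\zeta_{\ell,\infty}\|_D$ has a Gaussian tail.
\item Fix $0<r\le\ell<\infty$. As $m\to m_0$, $\zeta_{r,\ell}$ converges in $C^1(D)$ with all moments. The pair $(\zeta_{\ell,\infty}(0)\bmod2\pi,\ \zeta_{\ell,\infty}-\zeta_{\ell,\infty}(0))$ converges in law in $(\R/2\pi\mathbb Z)\times C^1(D)$. If $m_0=0$, the first component of the limit is uniform and independent of the second.
\end{enumerate}
\end{lemma}
\begin{proof}
For $j\ge1$ and $\ell\le\infty$, we have $\E|\nabla^j\zeta_{r,\ell}(x)|^2\le C_jr^{-2j}$. By Sobolev embedding, the supremum of $r|\nabla\zeta_{r,\ell}|$ over a cube of side $r$ has uniformly bounded moments. Summing moments of order larger than $d$ over a tiling, with the weights, proves (1). Gaussian concentration gives (2).

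The first claim in (3) follows in the same way from the $L^2$ convergence of the kernels and their derivatives. For the second, write $\zeta_{\ell,\infty}=\zeta_{\ell,L}+\zeta_{L,\infty}$, a sum of independent fields. We have $\E\|\nabla\zeta_{L,\infty}\|_D\le C/L$ uniformly in $m$. For fixed $L$, the variance of $\zeta_{L,\infty}(0)$ converges if $m_0>0$. It tends to infinity if $m_0=0$, and then $\zeta_{L,\infty}(0)$ becomes uniform modulo $2\pi$. Let $m\to m_0$ and then $L\to\infty$.
\end{proof}

\section{Proof of Lemma~\ref{lem:large}}\label{app:large}
Let $\kappa=1+\gamma/2$, and choose $c_1$ with $c_1\sum_{j\ge0}\ell_j^{\gamma/4}=\frac12$. For $j\ge k_*$ and $B'\in\mathcal B_j$, put
\[
Y_j(B'):=c_1^{-1}\ell_j^{1+\gamma/4}\sup_{\ell\in[\ell_{j+1},\ell_j]}\ \sup_{y\in B'}|\nabla(\chi\zeta_{\ell,\ell_j})(y)|,\qquad
\Sigma_j:=\Big(\sum_{B'\in\mathcal B_j}\big(Y_j(B')-\tfrac12\big)_+^2\Big)^{1/2}.
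\]

\emph{A deterministic bound.} If $B\in\mathcal B_k$ is bad, there are $y\in D$ and $\ell\in[\ell_{k+1},\ell_k]$ such that
\[
\Theta:=\ell_k^{-\kappa}\jb{(y-x_B)/\ell_k}^d\le|\nabla(\psi+W_\ell)(y)|\le\|\nabla\psi\|_\infty+\sum_{j=k_*}^kc_1\ell_j^{\gamma/4}\cdot\ell_j^{-\kappa}Y_j(B'_j),
\]
where $B_j'\in\mathcal B_j$ contains $y$. Hence either $2\|\nabla\psi\|_\infty\ge\Theta$, or for some $j\le k$,
\begin{equation}\label{eq:blame}
Y_j(B_j')\ge2^{(k-j)\kappa}\jb{(y-x_B)/\ell_k}^d .
\end{equation}

Fix $B'\in\mathcal B_j$, and write $Y=Y_j(B')$ and $i=k-j$. No cube $B\in\mathcal B_k$ satisfies \eqref{eq:blame} with $y\in B'$ unless $Y\ge2^{i\kappa}$. In that case, the number of such cubes is at most
\[
C\big(2^i+(2^{-i\kappa}Y)^{1/d}\big)^d\le C2^{i(d-\kappa)}Y .
\]
By \eqref{eq:p}, $d-\gamma\le p\kappa$ and $p>1$. So the total contribution of $B'$ to $\Xi$ is at most
\[
C\ell_j^\gamma\,Y\sum_{i\ge0:\ 2^{i\kappa}\le Y}2^{i(d-\gamma-\kappa)}\le C\ell_j^\gamma\,Y^p\1_{Y\ge1}.
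\]
The alternative involving $\psi$ is counted in the same way, with $j=0$, $D$ in place of $B'$, and $Y=2\|\nabla\psi\|_\infty$. Since $p\le2$, we have $Y^p\1_{Y\ge1}\le4(Y-\frac12)_+^2$. Therefore
\begin{equation}\label{eq:Xi}
\Xi\le C\|\nabla\psi\|_\infty^p+C\sum_{j\ge k_*}\ell_j^\gamma\Sigma_j^2 .
\end{equation}

\emph{Exponential moments.} The variables $\Sigma_j$ are independent, as they depend on disjoint slabs of the white noise. Under a shift $h\in L^2(\frac{dr}rdw)$, the Cauchy--Schwarz inequality shows that the square of the change in $Y_j(B')$ is at most
\[
C\ell_j^{\gamma/2}\int_{\ell_{j+1}}^{\ell_j}\frac{dr}r\int\jb{(w-x_{B'})/\ell_j}^{-d-1}|h(r,w)|^2dw .
\]
Summing over $B'$, we see that $\Sigma_j$, like each $Y_j(B')$, has Lipschitz constant at most $C\ell_j^{\gamma/4}$.

Doob's inequality and Sobolev embedding give $\E Y_j(B')\le C\ell_j^{\gamma/4}$. Only $O(\ell_j^{-d})$ cubes meet $D$, so concentration yields
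\[
\E\Sigma_j^2\le C\ell_j^{-d}\exp(-\ell_j^{-\gamma/2}/C)\le C .
\]
By concentration again, $\E e^{\theta_0\Sigma_j^2}\le C$ for some $\theta_0>0$ independent of $j$. Jensen's inequality then gives $\E e^{\theta\Sigma_j^2}\le e^{C\theta}$ for $0\le\theta\le\theta_0$.

Choose $k_*$ so that $C_0C\ell_{k_*}^\gamma\le\theta_0$, with $C$ from \eqref{eq:Xi}. The lemma follows from \eqref{eq:Xi}, independence and $\sum_j\ell_j^\gamma<\infty$.\qed

\begin{thebibliography}{99}
\bibitem{BW} R. Bauerschmidt and C. Webb, The Coleman correspondence at the free fermion point, \emph{J. Eur. Math. Soc.} 26 (2024).
\bibitem{BGN} G. Benfatto, G. Gallavotti and F. Nicol\`o, On the massive sine-Gordon equation in the first few regions of collapse, \emph{Comm. Math. Phys.} 83 (1982).
\bibitem{Bo} V. I. Bogachev, \emph{Gaussian Measures}, American Mathematical Society, 1998.
\bibitem{BRV} B. Bonnefont, H. Rajam\"aki and V. Vargas, Probabilistic ultraviolet renormalization of the two-dimensional Sine-Gordon model, arXiv:2610.32927.
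\bibitem{BK} D. C. Brydges and T. Kennedy, Mayer expansions and the Hamilton--Jacobi equation, \emph{J. Stat. Phys.} 48 (1987).
\bibitem{CHS} A. Chandra, M. Hairer and H. Shen, The dynamical sine-Gordon model in the full subcritical regime, arXiv:1808.02594.
\bibitem{DH} J. Dimock and T. R. Hurd, Sine-Gordon revisited, \emph{Ann. Henri Poincar\'e} 1 (2000).
\bibitem{Fr} J. Fr\"ohlich, Classical and quantum statistical mechanics in one and two dimensions: two-component Yukawa- and Coulomb systems, \emph{Comm. Math. Phys.} 47 (1976).
\bibitem{FP} J. Fr\"ohlich and Y. M. Park, Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems, \emph{Comm. Math. Phys.} 59 (1978).
\bibitem{Gi} J. Ginibre, General formulation of Griffiths' inequalities, \emph{Comm. Math. Phys.} 16 (1970).
\bibitem{GM} M. Gubinelli and S.-J. Meyer, The FBSDE approach to sine-Gordon up to $6\pi$, arXiv:2401.13648.
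\bibitem{LRV} H. Lacoin, R. Rhodes and V. Vargas, A probabilistic approach of ultraviolet renormalization in the boundary Sine-Gordon model, \emph{Probab. Theory Related Fields} 185 (2023).
\bibitem{Me} S.-J. Meyer, An FBSDE construction of the sine-Gordon EQFT for $\beta^2<\frac67\,8\pi$ and perturbative renormalization in the full subcritical regime, arXiv:2607.20632.
\bibitem{NRS} F. Nicol\`o, J. Renn and A. Steinmann, On the massive sine-Gordon equation in all regions of collapse, \emph{Comm. Math. Phys.} 105 (1986).
\bibitem{Pe} J. Pelai\v c, The subcritical finite-volume massive sine-Gordon model, arXiv:2508.13778.
\bibitem{Ra} A. F. Radu, Log-Sobolev inequality for the sine-Gordon model in the subcritical regime, arXiv:2611.01403.
\bibitem{Vi} S. Vihko, The massless sine-Gordon model with logarithmic correlations in arbitrary dimension, arXiv:2606.06657.
\end{thebibliography}
\end{document}
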